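\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\mR{\mathbb R}\def\mS{\mathbb S}\def\mE{\mathbb E}\def\mP{\mathbb P}\def\mI{\mathbb I}
\def\sL{\mathscr L}\def\sD{\mathscr D}
\def\cG{\mathcal G}\def\cP{\mathcal P}\def\cN{\mathcal N}\def\cT{\mathcal T}
\def\sfA{\mathsf A}\def\sfB{\mathsf B}
\def\1{\mathbf 1}\def\be{\mathbf e}\def\dif{{\rm d}}\def\e{{\rm e}}
\def\eps{\varepsilon}\def\p{\partial}\def\le{\leqslant}\def\ge{\geqslant}
\allowdisplaybreaks

\begin{document}

\title[Failure of Aleksandrov's and Krylov's estimates]{Failure of Aleksandrov's $L^d$ and Krylov's $L^{d+1}$ estimates for stable operators}
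\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha\in(1,2)$ and $d\ge3$, and let $\nu$ be any symmetric non-degenerate $\alpha$-stable L\'evy measure, singular or not. We show that Aleksandrov's maximum principle with the $L^d$ norm is false for
$$
\sL_\sigma u(x)=\int_{\mR^d}\big(u(x+\sigma(x)z)-u(x)-\sigma(x)z\cdot\nabla u(x)\big)\nu(\dif z)
$$
with $\sigma$ bounded, measurable and uniformly non-degenerate. It remains false in $L^p$ for $p=d+\eta\lfloor d/3\rfloor$, where $\eta>0$ depends only on $\alpha$. In fact every test function is a uniform limit of strong $H^{\alpha,p}$-solutions of such homogeneous equations with zero exterior data. Krylov's estimates for $\dif X_t=\sigma\,\dif Z_t$ fail in $L^p(\mR^d)$ and in $L^{p+1}(\mR^{1+d})$, even for smooth $\sigma$. The obstruction is that Hlawka's inequality for $|\cdot|^\alpha$ holds at $\alpha=1$ and at $\alpha=2$, but not in between.
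\end{abstract}

\maketitle

\section{Introduction}

Let $a$ be a measurable field of symmetric $d\times d$ matrices with $c_0^{-1}\mI\le a\le c_0\mI$. By Aleksandrov's maximum principle, also called the ABP estimate (see \cite[Theorem 9.1]{GT}), every $u\in W^{2,d}(B_1)\cap C(\overline{B_1})$ that vanishes on $\p B_1$ satisfies
\begin{align}\label{ABP}
\|u\|_{L^\infty(B_1)}\le c(d,c_0)\Big\|\sum_{i,j}a_{ij}\p_i\p_ju\Big\|_{L^d(B_1)}.
\end{align}
In particular, strong solutions in $W^{2,d}$ are unique. The probabilistic counterparts are Krylov's estimates \cite[Chapter 2]{Kr} for the corresponding diffusion $X$:
\begin{align}\label{KRY}
\mE\int_0^1|f(X_t)|\dif t\le c\|f\|_{L^d(\mR^d)},\qquad
\mE\int_0^1|f(t,X_t)|\dif t\le c\|f\|_{L^{d+1}(\mR^{1+d})}.
\end{align}
The exponents $d$ and $d+1$ work for every $c_0$, and no continuity of $a$ is needed. These estimates are the starting point of the theory once Schauder's estimates are no longer available. We ask whether they survive when Brownian motion is replaced by a stable process.

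Fix $\alpha\in(1,2)$. We study the operator
\begin{align}\label{LL}
\sL_\sigma u(x):=\int_{\mR^d}\big(u(x+\sigma(x)z)-u(x)-\sigma(x)z\cdot\nabla u(x)\big)\nu(\dif z)
\end{align}
and the stochastic differential equation
\begin{align}\label{SDE}
\dif X_t=\sigma(t,X_{t-})\,\dif Z_t,\qquad X_0=0,
\end{align}
where $Z$ is the symmetric L\'evy process with generator $\sL_{\mI}$. Our assumptions are as follows.

\begin{enumerate}[\bf (H$_\nu$)]
\item There is a finite symmetric measure $\Sigma$ on the unit sphere $S^{d-1}$ such that
$$
\nu(A)=\int_0^\infty\!\!\int_{S^{d-1}}1_A(rz)\,\Sigma(\dif z)\frac{\dif r}{r^{1+\alpha}},\qquad
\int_{S^{d-1}}|\xi\cdot z|^\alpha\,\Sigma(\dif z)>0\quad(\xi\ne0).
$$
\end{enumerate}
\begin{enumerate}[\bf (H$_\sigma$)]
\item The matrix field $\sigma$ is Borel measurable, and $c_0^{-1}|\xi|\le|\sigma\xi|\le c_0|\xi|$ everywhere, for all $\xi\in\mR^d$.
\end{enumerate}
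Both the rotationally invariant and the cylindrical stable measures satisfy {\bf (H$_\nu$)}.

When $\sigma$ is H\"older continuous, Hao, Wang and Wu \cite{HWW} proved Schauder's estimates for \eqref{LL}, allowing also a drift and a variable jump intensity. Fern\'andez-Real and Ros-Oton \cite{FR} obtained Schauder and Cordes--Nirenberg estimates for general singular kernels. For merely measurable coefficients, the nonlocal ABP estimate of Caffarelli and Silvestre \cite{CS} involves suprema of the right-hand side over cubes, and gives no integral bound. Guillen and Schwab \cite{GS} asked for such a bound. For kernels of the special form $y^TA(x)y\,|y|^{-d-\alpha-2}$ they proved one involving the $L^d$ and $L^\infty$ norms. For the same class, Kitano \cite{Ki1,Ki2} obtained estimates with the $L^d$ norm alone.

In the opposite direction, Jiang and Xu \cite{JX} recently disproved all $L^p$ estimates for general kernels comparable to $|y|^{-d-\alpha}$. Foondun \cite{Fo} did so for operators of variable order. Both constructions rely on a lack of homogeneity in the jump variable, so neither applies to stable operators such as \eqref{LL}. These are the closest relatives of $\sum a_{ij}\p_i\p_j$: they are homogeneous of one fixed order, and the class is invariant under linear changes of variables. Scaling only demands $p>d/\alpha$, and to our knowledge no obstruction to the exponent $d$ was known for them.

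Our main result is that the exponent $d$ is wrong, by an amount proportional to the dimension. We write $H^{\alpha,p}=\{u\in L^p(\mR^d):\Delta^{\alpha/2}u\in L^p(\mR^d)\}$.

\begin{theorem}\label{MAIN}
For each $\alpha\in(1,2)$ there is $\eta=\eta(\alpha)>0$ with the following property. Let $d\ge3$, assume {\bf (H$_\nu$)}, and put
$$
p:=d+\eta\lfloor d/3\rfloor.
$$
There is $c_0=c_0(d,\alpha,\nu)$ such that for any $\varphi\in C_c^\infty(B_1)$ and $\eps>0$ one can find $\sigma$ satisfying {\bf (H$_\sigma$)} and a continuous $u\in H^{\alpha,p}$ for which the following hold.
\begin{enumerate}[\rm(i)]
\item $\|u-\varphi\|_\infty\le\eps$ and $u=0$ outside $B_1$. The function $u$ is smooth on an open set $O\subset B_1$ of full measure, and
$$
\sL_\sigma u(x)=0\quad\text{for every }x\in O.
$$
\item There are $u_j\in C_c^\infty(B_1)$ converging to $u$ uniformly and in $H^{\alpha,p}$, and smooth $\sigma_j$ satisfying {\bf (H$_\sigma$)}, such that
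$$
\|\sL_\sigma u_j\|_{L^p(B_1)}+\|\sL_{\sigma_j}u_j\|_{L^p(B_1)}\to0.
$$
\end{enumerate}
\end{theorem}

Thus strong solutions of the Dirichlet problem are not unique in $H^{\alpha,d}$, nor in $H^{\alpha,p}$. The analogue of \eqref{ABP} fails for every exponent in $[1,p]$, even if the constant may depend on $\sigma$. The parabolic version holds with $p+1$ in place of $p$ (Theorem \ref{BOTH}). It leads to the failure of both estimates in \eqref{KRY}.

\begin{theorem}\label{KRYLOV}
Let $\alpha,d,\nu$ and $p$ be as in Theorem \ref{MAIN}. There is $c_0\ge1$ such that the following hold.
\begin{enumerate}[\rm(i)]
\item There are a smooth time-independent $\sigma$ satisfying {\bf (H$_\sigma$)} and $0\le f\in L^1\cap L^p(\mR^d)$ such that the unique strong solution of \eqref{SDE} satisfies $\mE\int_0^1f(X_t)\dif t=\infty$.
\item There are a smooth $\sigma(t,x)$ satisfying {\bf (H$_\sigma$)} and $0\le f\in L^1\cap L^{p+1}(\mR^{1+d})$ such that the unique strong solution of \eqref{SDE} satisfies $\mE\int_0^1f(t,X_t)\dif t=\infty$.
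\end{enumerate}
\end{theorem}

\begin{remark}
Roughness of the kernel in the jump variable plays no role. If $\nu$ is rotationally invariant, the kernel of $\sL_\sigma$ is a multiple of $|\det\sigma(x)|^{-1}|\sigma(x)^{-1}y|^{-d-\alpha}$. It is even, homogeneous, smooth in $y\neq0$ and comparable to $|y|^{-d-\alpha}$. At the other extreme, in $\mR^3$ one can use a sum of seven one-dimensional fractional Laplacians in fixed directions, with only their coefficients depending on $x$ (Corollary \ref{SEVEN}).
\end{remark}

\begin{remark}
For rotationally invariant $\nu$, the operator $\inf_{\det T=1}\sL_T$ is the fractional Monge--Amp\`ere operator of Caffarelli and Charro \cite{CC}. Our $\sigma$ has positive determinant, so this operator is bounded above by $(\det\sigma)^{-\alpha/d}\sL_\sigma$. Hence, for $d\ge3$ and $\alpha\in(1,2)$, the $L^d$ norm of its positive part does not control $\inf u$, in contrast with $(\det\nabla^2u)^{1/d}$.
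\end{remark}

\begin{remark}
The number $\eta$ given by the proof is very small, and $c_0$ is large. Guillen and Schwab \cite[Section 2.3]{GS} suggested that an estimate might hold for some $p>d$. For stable operators, Theorem \ref{MAIN} shows that an exponent valid for all $c_0$ must be at least $(1+\eta/5)d$. We make no claim about larger exponents, about $d\le2$, or about $\alpha\le1$.
\end{remark}

The proof is by convex integration. We use laminates as in M\"uller and \v Sver\'ak \cite{MS}, and iterate them in the manner of the staircase laminates of Faraco \cite{Fa}; see also \cite{AFS} for their use in the $L^p$ theory of elliptic equations. The Hessian is replaced by the family of fractional second derivatives in all directions $\theta$. Rank-one matrices are replaced by the functions $\theta\mapsto|\xi\cdot\theta|^\alpha$. For $\alpha=2$ the determinant prevents any counterexample in $L^d$. The new ingredient is Lemma \ref{KEY}, which builds a laminate that beats the determinant out of the failure of Hlawka's inequality
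\begin{align}\label{HL}
|a|^\alpha+|b|^\alpha+|c|^\alpha+|a+b+c|^\alpha\ge|a+b|^\alpha+|b+c|^\alpha+|c+a|^\alpha.
\end{align}
This inequality holds for $\alpha\le1$ \cite{Re} and is an identity for $\alpha=2$. For $1<\alpha<2$ it is false at $a=b=c=1$, as noted for instance in \cite{Le}.

Section \ref{S2} introduces laminates and realizes them by smooth functions. Section \ref{S3} constructs the laminates that we need. The two theorems are proved in Section \ref{S4}.

We use the following notation.
\begin{itemize}
\item $B(x,r)$ is the open ball, $B_r:=B(0,r)$, and $|U|$ is the Lebesgue measure of $U$.
\item $e_1,\dots,e_d$ is the standard basis of $\mR^d$, and $\mI$ is the identity matrix.
\item $C$ denotes a constant whose value may change from line to line.
\end{itemize}

\section{Preliminaries}\label{S2}

\subsection{Directional operators}
For $\theta\in\mR^d$ define
$$
D_\theta u(x):=c_\alpha\int_\mR\big(u(x+r\theta)+u(x-r\theta)-2u(x)\big)\frac{\dif r}{|r|^{1+\alpha}},
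$$
where $c_\alpha>0$ is chosen so that the symbol is $-|\xi\cdot\theta|^\alpha$. This makes sense whenever $u$ is bounded and continuous, and is $C^2$ near $x$. It is even and $\alpha$-homogeneous in $\theta$. Since $\Sigma$ is symmetric,
\begin{align}\label{REP}
\sL_\sigma u(x)=\frac1{4c_\alpha}\int_{S^{d-1}}D_{\sigma(x)z}u(x)\,\Sigma(\dif z).
\end{align}

Let $\mS_0:=\{\theta\in\mR^d:\sum_i|\theta_i|^\alpha=1\}$. We treat an elliptic and a parabolic case together.
\begin{itemize}
\item[(E)] $n:=d$, $y:=x$, $\Omega:=B_1$ and $\mS:=\mS_0$.
\item[(P)] $n:=d+1$, $y:=(t,x)$, $\Omega:=(-1,1)\times B_1$ and $\mS:=\mS_0\cup\{*\}$. Here $*$ is an extra isolated point, and $D_*:=\p_t$.
\end{itemize}
Let $\cG$ be the space of real continuous functions on $\mS$ that are even on $\mS_0$, with the supremum norm $\|\cdot\|$. Each $g\in\cG$ is extended from $\mS_0$ to $\mR^d$ by $\alpha$-homogeneity. For $u\in C_c^\infty(\mR^n)$ put
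$$
\sD u(y):=\big(\omega\mapsto D_\omega u(y)\big)\in\cG.
$$
By Fourier inversion, $\sD u:\mR^n\to\cG$ is bounded and uniformly continuous.

The \emph{waves} are the following elements of $\cG$. For $0\ne\xi\in\mR^d$,
$$
\psi_\xi(\theta):=|\xi\cdot\theta|^\alpha,\qquad\psi_\xi(*):=0.
$$
In case (P), the indicator $\psi_*$ of the point $*$ is also a wave. We list $e_1,\dots,e_d$, followed by $*$ in case (P), as $\omega_1,\dots,\omega_n$, and we write $\psi_i:=\psi_{\omega_i}$. If $\1$ denotes the function equal to one on $\mS$, then
\begin{align}\label{ONE}
\sum_{i=1}^n\psi_i=\1,\qquad\psi_i(\omega_j)=\delta_{ij}.
\end{align}

\begin{lemma}\label{OSC}
Let $\psi$ be a wave, let $\chi\in C_c^\infty(\mR^n)$, and let $h$ be smooth and $1$-periodic on $\mR$ with mean zero. There are a linear form $\ell\ne0$ on $\mR^n$ and smooth functions $v_N$ supported in ${\rm supp}\,\chi$ such that, as $N\to\infty$,
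$$
\|v_N\|_\infty+\sup_{y\in\mR^n}\big\|\sD v_N(y)-\chi(y)h(N\ell(y))\psi\big\|\to0.
$$
\end{lemma}

\begin{proof}
Suppose that $\psi=\psi_\xi$. Take $\ell(y)=\xi\cdot x$, write $h(s)=\sum_{k\ne0}h_k\e^{2\pi iks}$, and define the real function
$$
v_N:=-\chi\sum_{k\ne0}h_k|2\pi kN|^{-\alpha}\e^{2\pi ikN\xi\cdot x}.
$$
We have $\big||a+b|^\alpha-|a|^\alpha\big|\le C(|a|^{\alpha-1}|b|+|b|^\alpha)$. Hence Fourier inversion for $\chi$ gives, for $|\lambda|\ge1$ and uniformly in $y$ and $\theta\in\mS_0$,
$$
\big|D_\theta(\chi\e^{i\lambda\xi\cdot x})+|\lambda|^\alpha\psi_\xi(\theta)\chi\e^{i\lambda\xi\cdot x}\big|\le C|\lambda|^{\alpha-1}.
$$
Summing over $k$, we get $D_\theta v_N=\chi h(N\ell)\psi_\xi(\theta)+O(N^{-1})$. Moreover $v_N$, and $\p_tv_N$ in case (P), are $O(N^{-\alpha})$.

If $\psi=\psi_*$, take $\ell(y)=t$ and $v_N:=N^{-1}\chi\tilde h(Nt)$, where $\tilde h$ is a periodic primitive of $h$. Then $\p_tv_N=\chi h(Nt)+O(N^{-1})$ and $D_\theta v_N=N^{-1}\tilde h(Nt)D_\theta\chi=O(N^{-1})$.
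\end{proof}

\subsection{Laminates}

\begin{definition}
A \emph{laminate issued from} $g\in\cG$ is a $\cG$-valued random variable on a finite probability space, obtained from the constant $g$ by finitely many splittings. A \emph{splitting} along a wave $\psi$, with parameters $a,b>0$, replaces one atom of weight $\lambda$ and value $g'$ by two atoms:
$$
g'+a\psi\ \text{ with weight }\frac{\lambda b}{a+b},\qquad
g'-b\psi\ \text{ with weight }\frac{\lambda a}{a+b}.
$$
\end{definition}

If $Y$ is a laminate issued from $g$, then $g'+rY$ is a laminate issued from $g'+rg$ for all $g'\in\cG$ and $r\ne0$. Replacing an atom by a laminate issued from its value gives a laminate again.

\begin{lemma}\label{REAL}
Let $Y$ be a laminate issued from $0$, with atoms of weights $\lambda_i$ and values $g_i$. There is $M<\infty$ such that for every bounded open $U\subset\mR^n$ and $\eps\in(0,1)$ there are $v\in C_c^\infty(U)$ and disjoint open sets $U_i\subset U$ with
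\begin{enumerate}[\rm(a)]
\item $\|v\|_\infty\le\eps$, $\|\sD v\|\le M$ on $\mR^n$, and $\|\sD v\|\le\eps$ outside $U$;
\item $\|\sD v-g_i\|\le\eps$ on $U_i$, and $|U_i|\ge(1-\eps)\lambda_i|U|$.
\end{enumerate}
In particular, $|U\setminus\bigcup_iU_i|\le\eps|U|$ and $|U_i|\le(\lambda_i+\eps)|U|$.
\end{lemma}

\begin{proof}
We argue by induction on the number of splittings. If there are none, take $v=0$. Otherwise, let $v$ and $U_i$ be given, with $\eps/4$ in place of $\eps$, for the laminate preceding the last splitting. Say that this splitting acts on $g_1$, with data $\psi,a,b$.

By mollifying a step function, choose a smooth $1$-periodic $h$ of mean zero with $-b\le h\le a$ such that $h=a$ on $I_+$ and $h=-b$ on $I_-$. Here $I_\pm$ are periodic open sets whose densities are at least $(1-\eps/4)b/(a+b)$ and $(1-\eps/4)a/(a+b)$, respectively. Choose $\chi\in C_c^\infty(U_1)$ with $0\le\chi\le1$, equal to one on an open set $U'$ with $|U'|\ge(1-\eps/4)|U_1|$.

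Let $v_N$ and $\ell$ be given by Lemma \ref{OSC}, and put $U_\pm:=\{y\in U':N\ell(y)\in I_\pm\}$. As $N\to\infty$, $|U_\pm|$ tends to $|U'|$ times the density of $I_\pm$. For large $N$ the function $v+v_N$ has the required properties, with $U_1$ replaced by $U_+$ and $U_-$. The constant $M$ increases by at most $(a+b)\|\psi\|+1$.
\end{proof}

\section{Construction of the laminates}\label{S3}

\subsection{Three-dimensional case}
In this subsection we work in $\mR^3$. We use only the seven waves $\psi_\xi$ with $\xi\in\{0,1\}^3\setminus\{0\}$, and all functions lie in their linear span. Put
$$
\be:=e_1+e_2+e_3,\qquad w:=\psi_{e_1}+\psi_{e_2}+\psi_{e_3},
$$
$$
\Theta:=\{e_1,\ e_2,\ e_3,\ e_1-e_2,\ e_2-e_3,\ e_3-e_1,\ \be\}.
$$
Let $\cP$ be the set of $g$ that are nonnegative and not identically zero on $\Theta$. Let $\cP_+$ be the set of $g$ that are strictly positive on $\Theta$. For $g\in\cP$ define
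$$
\Phi_0(g):=g(e_1)g(e_2)g(e_3)\,1_{\cP_+}(g),\qquad\Phi(g):=\inf_Y\mE\Phi_0(Y),
$$
where $Y$ runs over the laminates issued from $g$ with values in $\cP$. Then $0\le\Phi\le\Phi_0$. If $\psi$ is one of the seven waves, $a,b>0$ and $g-b\psi\in\cP$, then $g$ and $g+a\psi$ belong to $\cP$, and
\begin{align}\label{CVX}
\Phi(g)\le\frac b{a+b}\Phi(g+a\psi)+\frac a{a+b}\Phi(g-b\psi).
\end{align}
Note that $\Phi_0(w)=1$. The next lemma is the heart of the paper.

\begin{lemma}\label{KEY}
If $\alpha\in(1,2)$, then $\Phi(w)<1$.
\end{lemma}

\begin{proof}
Below, $\{i,j,k\}=\{1,2,3\}$.

({\it Step 1}) We claim that for all $g\in\cP$,
\begin{align}\label{ST1}
\Phi(g)\le g(e_i-e_j)g(e_j)g(e_k).
\end{align}
We may assume $g\in\cP_+$, since otherwise $\Phi(g)=0$. Let $b$ be the largest number such that $g-b\psi_{e_i}\ge0$ on $\Theta$. Then $0<b\le g(e_i-e_j)$. The function $g-b\psi_{e_i}$ is positive at $e_j$ and vanishes somewhere on $\Theta$, so it lies in $\cP\setminus\cP_+$. By \eqref{CVX} and $\Phi\le\Phi_0$,
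$$
\Phi(g)\le\frac b{a+b}\big(g(e_i)+a\big)g(e_j)g(e_k).
$$
Letting $a\to\infty$ gives \eqref{ST1}.

({\it Step 2}) Let $\xi=e_i+e_j$ and $b>0$, and suppose that $g-b\psi_\xi\in\cP$. The wave $\psi_\xi$ vanishes at $e_i-e_j$ and at $e_k$. So \eqref{ST1} gives
$$
\Phi(g+a\psi_\xi)\le g(e_i-e_j)\big(g(e_j)+a\big)g(e_k).
$$
Inserting this in \eqref{CVX} and letting $a\to\infty$, we obtain
\begin{align}\label{ST2}
\Phi(g)\le\Phi(g-b\psi_\xi)+b\,g(e_i-e_j)g(e_k).
\end{align}

({\it Step 3}) Consider
$$
g_t:=w+\psi_\be-t\big(\psi_{e_1+e_2}+\psi_{e_2+e_3}+\psi_{e_3+e_1}\big).
$$
Direct evaluation gives
$$
g_t(e_i)=g_t(e_i-e_j)=2(1-t),\qquad g_t(\be)=3+3^\alpha-3\cdot2^\alpha t.
$$
Thus $g_t(\be)$ vanishes at $t_*:=(3+3^\alpha)/(3\cdot2^\alpha)$, and clearly $t_*>1/2$. Writing a third difference of $s^\alpha$ as an integral, we find
$$
3^\alpha-3\cdot2^\alpha+3=\alpha(\alpha-1)(\alpha-2)\int_{[0,1]^3}(s_1+s_2+s_3)^{\alpha-3}\dif s<0.
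$$
This is the failure of \eqref{HL}, and it says that $t_*<1$. Therefore $g_{t_*}\in\cP\setminus\cP_+$, and $\Phi(g_{t_*})=0$.

Let $0\le t<t+b\le t_*$. We pass from $g_t$ to $g_{t+b}$ by subtracting the three waves one at a time. All intermediate functions lie between $g_{t_*}$ and $g_t$, so they belong to $\cP$. Three applications of \eqref{ST2} give
$$
\Phi(g_t)\le\Phi(g_{t+b})+12b(1-t)^2.
$$
Sum over a partition of $[0,t_*]$ and let its mesh tend to zero. With $\beta:=(1-t_*)^3\in(0,1/8)$, we get
\begin{align}\label{ST3}
\Phi(w+\psi_\be)\le12\int_0^{t_*}(1-t)^2\dif t=4(1-\beta).
\end{align}

({\it Step 4}) On $\Theta$, the function $w-\beta\psi_\be$ takes the values $1-\beta$, $2$ and $3-3^\alpha\beta$, all of them positive. Apply \eqref{CVX} with $\psi=\psi_\be$, $a=1$ and $b=\beta$. By \eqref{ST3} and $\Phi\le\Phi_0$,
$$
\Phi(w)\le\frac{4\beta(1-\beta)+(1-\beta)^3}{1+\beta}=1-\beta^2<1.\qedhere
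$$
\end{proof}

We now turn this gain into a laminate that either reproduces a large multiple of $w$ or stops being positive.

\begin{lemma}\label{CYC3}
There are $\gamma\in(0,1)$, $m\in(0,1]$ and $R\ge1$, depending only on $\alpha$, with the following property. For each $L\ge R+1$ there are a laminate $Y$ issued from $w$ and an event $\sfA$ with $\mP(\sfA)\le\gamma L^{-3}$ such that
\begin{enumerate}[\rm(a)]
\item on $\sfA$, $|Y-Lw|\le Rw$ on $\mR^3$;
\item off $\sfA$, there are $\theta,\theta'\in\Theta$ with $Y(\theta)\le0$ and $Y(\theta')\ge mw(\theta')$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{KEY}, fix a laminate $Y_0$ issued from $w$, with values in $\cP$, and $\gamma\in(0,1)$ such that $\mE\Phi_0(Y_0)\le\gamma$. It has finitely many values $g$. So we can choose $R\ge1$ such that all of them satisfy
$$
g(e_i)\le R,\qquad\Big|g-\sum_ig(e_i)\psi_{e_i}\Big|\le Rw.
$$
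Choose $m\in(0,1]$ such that $\max_\Theta g/w\ge m$ for all of them, and $\min_ig(e_i)\ge m$ for those in $\cP_+$.

Atoms with values outside $\cP_+$ are left unchanged, and they satisfy (b). An atom with value $g\in\cP_+$ is split along $\psi_{e_1}$ with $a=L-g(e_1)$ and $b=g(e_1)$. The upper atom has relative weight $g(e_1)/L$. We split it in the same way along $\psi_{e_2}$, and then split the new upper atom along $\psi_{e_3}$.

Each of the three lower atoms vanishes at one $e_i$ and is at least $m$ at the other two, so it satisfies (b). The last upper atom has relative weight $\Phi_0(g)L^{-3}$ and value $Lw+g-\sum_ig(e_i)\psi_{e_i}$. Let $\sfA$ consist of these last upper atoms.
\end{proof}

\subsection{General case}
We return to $d\ge3$, in either case (E) or (P). Put $k:=\lfloor d/3\rfloor$ and group the first $3k$ coordinates into $k$ blocks of three. Let $\Theta_d\subset\mS$ consist of $\omega_1,\dots,\omega_n$ together with a copy of $\Theta$ in each block, rescaled so as to lie on $\mS_0$.

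\begin{lemma}\label{CYC}
For each $L\ge R+1$ there are a laminate $Y$ issued from $\1$ and an event $\sfA$ with $\mP(\sfA)\le\gamma^kL^{-n}$ such that
$$
\|Y-L\1\|\le R\ \text{ on }\sfA,\qquad
\min_{\Theta_d}Y\le0\ \text{ and }\ \max_{\Theta_d}Y\ge m\ \text{ off }\sfA.
$$
\end{lemma}

\begin{proof}
By \eqref{ONE}, $\1=w_1+\dots+w_k+\sum_{i>3k}\psi_i$, where $w_j$ is the copy of $w$ in the $j$th block. We process these summands in order, and stop at the first failure.

The summand $w_j$ is replaced by the laminate of Lemma \ref{CYC3} in its block. Success means that the event of that lemma occurs. A summand $\psi_i$ is split into $L\psi_i$, a success of relative weight $1/L$, and $0$, a failure. Let $\sfA$ be the event that all steps succeed. Then $\mP(\sfA)\le\gamma^kL^{-n}$, and on $\sfA$ we have $|Y-L\1|\le R\sum_jw_j\le R$ on $\mS$.

The waves used for one summand vanish at the points of $\Theta_d$ belonging to the other summands. Hence, if the failure occurs in a block, the assertion follows from Lemma \ref{CYC3}(b). If it occurs at $\psi_i$, then $Y(\omega_i)=0$ and $Y(e_1)\ge L-R\ge m$.
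\end{proof}

We now fix constants that depend only on $\alpha$. First choose $\delta\in(0,m/2]$ with $\gamma(1-\delta)^{-6}<1$. Next put
$$
L:=2(R+1)/\delta,\qquad K:=L/(1-\delta).
$$
Finally choose $\eta>0$ with $\gamma(1-\delta)^{-6}K^\eta<1$, and set
$$
q:=n+\eta k.
$$
Thus $q=p$ in case (E) and $q=p+1$ in case (P). Let $Y$ and $\sfA$ be given by Lemma \ref{CYC} for this $L$. Since $n\le3k+3\le6k$,
\begin{align}\label{RHO}
\rho:=\mP(\sfA)K^q\le\gamma^k(1-\delta)^{-n}K^{\eta k}<1.
\end{align}

Call a positive linear functional $\pi$ on $\cG$ a \emph{mean} if $\pi(\1)=1$. A family of means $(\pi_\omega)_{\omega\in\Theta_d}$ is \emph{admissible} if
\begin{align}\label{ADM}
|\pi_\omega(g)-g(\omega)|\le\delta/4
\end{align}
for all $\omega\in\Theta_d$, whenever $g$ is a value of $Y$ or one of $\psi_1,\dots,\psi_n$. These are finitely many conditions. In Section \ref{S4} the means will come from uniformly elliptic operators. For an admissible family, define
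$$
\cT:=\Big\{g\in\cG:\ \min_{\omega}\pi_\omega(g)<0<\max_\omega\pi_\omega(g)\Big\}.
$$
This set is open, and invariant under multiplication by nonzero real numbers.

\begin{proposition}\label{STAIR}
There is $C_1<\infty$ such that for every $\eps>0$ there are a laminate $W$ issued from $0$ and an event $\sfB$ with
$$
\mE(\|W\|+2)^q\le C_1,\qquad\mE\big[(\|W\|+2)^q1_\sfB\big]\le\eps,
$$
and such that, off $\sfB$, we have $W+g\in\cT$ for all $g\in\cG$ with $\|g\|\le2$.
\end{proposition}

\begin{proof}
Put $V:=Y-\1$ and $\cN:=\{g:\|g-(1-\delta)\1\|\le\delta/2\}$. We claim that for every $g\in\cN$,
\begin{align}\label{ALT}
g+V\in K\cN\ \text{ on }\sfA,\qquad g+V\in\cT\ \text{ off }\sfA.
\end{align}
Indeed, $g+V=Y+(g-\1)$, and $-3\delta/2\le g-\1\le-\delta/2$ on $\mS$. On $\sfA$ this gives
$$
\|g+V-K(1-\delta)\1\|\le R+1\le K\delta/2.
$$
Off $\sfA$, take $\omega,\omega'\in\Theta_d$ with $Y(\omega)\le0$ and $Y(\omega')\ge m\ge2\delta$. By \eqref{ADM},
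$$
\pi_\omega(g+V)\le\tfrac\delta4-\tfrac\delta2<0,\qquad
\pi_{\omega'}(g+V)\ge2\delta-\tfrac\delta4-\tfrac{3\delta}2>0.
$$
This proves \eqref{ALT}.

Let $a:=4/\delta\ge8$ and $S:=a\sum_{i=1}^ns_i\psi_i$, where the $s_i$ are independent fair signs. This is a laminate issued from $0$. Let $\|g\|\le2$. By \eqref{ONE} and \eqref{ADM},
$$
s_i\pi_{\omega_i}(S)\ge a\big(2\pi_{\omega_i}(\psi_i)-1\big)\ge\tfrac34a>2.
$$
So $S+g\in\cT$ unless all the signs agree, and we put $W:=S$ on the event that they do not agree.

If all the signs equal $s$, then $S+g\in sa'\cN$, where $a':=a/(1-\delta)$. On this event we put
$$
W:=S+sa'\sum_{j=0}^{J-1}K^jV_{j+1}1_{\sfA_1\cap\dots\cap\sfA_j},
$$
where the $(V_j,\sfA_j)$ are independent copies of $(V,\sfA)$. Then $W$ is a laminate issued from $0$. Let $\sfB$ be the event that all signs agree and that $\sfA_1,\dots,\sfA_J$ all occur.

Apply \eqref{ALT} inductively. On $\sfA_1\cap\dots\cap\sfA_j$, the value after $j$ additions, plus $g$, lies in $sa'K^j\cN$. At the first failure it lies in $\cT$, and nothing more is added. Hence $W+g\in\cT$ off $\sfB$.

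Exactly $j\ge1$ terms are added with probability at most $\mP(\sfA)^{j-1}$, and then $\|W\|+2\le CK^j$. By \eqref{RHO},
$$
\mE(\|W\|+2)^q\le C+C\sum_{j\ge1}\rho^{j-1},\qquad
\mE\big[(\|W\|+2)^q1_\sfB\big]\le C\rho^J,
$$
with $C$ independent of $J$. It remains to take $J$ large.
\end{proof}

\section{Proofs of Theorems \ref{MAIN} and \ref{KRYLOV}}\label{S4}

\subsection{Convex integration}
Fix an admissible family of means. For $u\in C_c^\infty(\Omega)$ define
$$
\Gamma(u):=\{y\in\overline\Omega:\sD u(y)\notin\cT\},\qquad I(u):=\int_{\Gamma(u)}\|\sD u\|^q\dif y.
$$
The set $\Gamma(u)$ is compact.

\begin{lemma}\label{STEP}
Let $u\in C_c^\infty(\Omega)$, let $F\subset\Omega\setminus\Gamma(u)$ be compact, and let $\eps>0$. There is $v\in C_c^\infty(\Omega\setminus F)$ such that
\begin{enumerate}[\rm(a)]
\item $\|v\|_\infty\le\eps$, and $\|\sD v\|\le\eps$ outside $\Omega$;
\item $\Gamma(u+v)\cap F=\emptyset$, and $|\Gamma(u+v)|+I(u+v)\le\eps$;
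\item $\int_\Omega\|\sD v\|^q\dif y\le(C_1+1)(I(u)+\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tile $\mR^n$ by closed cubes of side $h$, and let $Q_j$ be the finitely many cubes that meet $\Gamma(u)$. Put
$$
U_j:=\Omega\cap{\rm int}\,Q_j,\qquad r_j:=h+\max_{Q_j}\|\sD u\|.
$$
Since $\Gamma(u)$ is compact and $\sD u$ is uniformly continuous, we can fix $h$ so small that no $Q_j$ meets $F$ and
\begin{align}\label{RIE}
\sum_jr_j^q|U_j|\le I(u)+\eps.
\end{align}
Let $F'$ be the intersection of $\overline\Omega$ with the union of the other cubes. It is compact, contains $F$ and does not meet $\Gamma(u)$. Together with the $U_j$ it covers $\overline\Omega$ up to a null set.

Let $W$ and $\sfB$ be given by Proposition \ref{STAIR} with parameter $\eps_1$, and let $\lambda_i,g_i$ be the weights and values of the atoms of $W$. Apply Lemma \ref{REAL} to $W$ in each $U_j$, with parameter $\eps_2$. This gives functions $v_j$, sets $U_{j,i}$ and a constant $M$ independent of $\eps_2$. Set $v:=\sum_jr_jv_j$. In what follows $o(1)$ refers to $\eps_2\to0$, with $h$ and $\eps_1$ fixed.

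By Lemma \ref{REAL}(a), $\|v\|_\infty=o(1)$, and uniformly
$$
\sD v=o(1)\ \text{ outside }\bigcup_jU_j,\qquad\sD v=r_j\sD v_j+o(1)\ \text{ on }U_j.
$$
This gives (a). The set $\sD u(F')$ is a compact subset of the open set $\cT$, so $\Gamma(u+v)\cap F'=\emptyset$ for small $\eps_2$. Also, for small $\eps_2$, on $U_{j,i}$ we have
$$
\|\sD v-r_jg_i\|\le r_j,\qquad\|\sD(u+v)-r_jg_i\|\le2r_j.
$$
Thus $\Gamma(u+v)$ does not meet $U_{j,i}$ unless the atom $i$ belongs to $\sfB$. The rest of $U_j$, outside all the $U_{j,i}$, has measure at most $\eps_2|U_j|$. There $\|\sD v\|$ and $\|\sD(u+v)\|$ are at most $r_j(M+2)$.

Using $|U_{j,i}|\le(\lambda_i+\eps_2)|U_j|$ and $\mP(\sfB)\le\eps_1$, we conclude that
\begin{align*}
|\Gamma(u+v)|+I(u+v)&\le\eps_1\sum_j(1+r_j^q)|U_j|+o(1),\\
\int_\Omega\|\sD v\|^q\dif y&\le C_1\sum_jr_j^q|U_j|+o(1).
\end{align*}
Choose first $\eps_1$ and then $\eps_2$ small, and use \eqref{RIE}.
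\end{proof}

\begin{proposition}\label{LIM}
Let $\varphi\in C_c^\infty(\Omega)$ and $\eps>0$. There are $u_j\in C_c^\infty(\Omega)$ converging uniformly to a function $u$ with $\|u-\varphi\|_\infty\le\eps$, and an open set $O\subset\Omega$ of full measure, such that
\begin{enumerate}[\rm(a)]
\item $u$ is smooth on $O$, and $\sD u_j\to\sD u$ in $\cG$ at every point of $O$;
\item $(\sD u_j)$ is a Cauchy sequence in $L^q(\mR^n;\cG)$;
\item $\min_\omega\pi_\omega(\sD u(y))\le0\le\max_\omega\pi_\omega(\sD u(y))$ for every $y\in O$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eps_j:=2^{-j}\eps$, $u_0:=\varphi$ and $F_0:=\emptyset$. Given $u_{j-1}$ and $F_{j-1}$, let $v_j$ be given by Lemma \ref{STEP} with parameter $\eps_j$, and set $u_j:=u_{j-1}+v_j$. By Lemma \ref{STEP}(b) we can choose a compact set $F_j$ with
$$
F_{j-1}\subset F_j\subset\Omega\setminus\Gamma(u_j),\qquad|\Omega\setminus{\rm int}\,F_j|\le2\eps_j.
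$$
Then $u_j$ converges uniformly to some $u$ with $\|u-\varphi\|_\infty\le\eps$, and $O:=\bigcup_j{\rm int}\,F_j$ has full measure in $\Omega$.

Let $y\in{\rm int}\,F_j$ and $l\ge j$. We have $u_l=u$ on $F_j$, so $u$ is smooth near $y$, and
$$
\|\sD u_l(y)-\sD u(y)\|\le C_y\|u_l-u\|_\infty\to0.
$$
Since $\sD u_l(y)\in\cT$, both (a) and (c) follow.

For $j\ge2$, Lemma \ref{STEP} gives $\int_\Omega\|\sD v_j\|^q\dif y\le C\eps_j$, and $\|\sD v_j\|\le\eps_j$ outside $\Omega$. If $|x|\ge2$ and $\theta\in\mS_0$, the set of $r$ with $x\pm r\theta\in B_1$ has bounded measure and lies in $\{|r|\ge|x|/C\}$. Hence $\|\sD v_j(y)\|\le C\eps_j|x|^{-1-\alpha}$ for $|x|\ge2$. In case (P), $\sD v_j$ also vanishes for $|t|\ge1$. As $q>d$, we obtain $\|\sD v_j\|_{L^q(\mR^n;\cG)}\le C\eps_j^{1/q}$. This is summable, which proves (b).
\end{proof}

\subsection{Choice of the coefficients}
Write $\mathscr A_\sigma:=\sL_\sigma$ in case (E) and $\mathscr A_\sigma:=\p_t+\sL_\sigma$ in case (P). The following theorem contains Theorem \ref{MAIN} as case (E).

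\begin{theorem}\label{BOTH}
Assume {\bf (H$_\nu$)}. There is $c_0=c_0(d,\alpha,\nu)$ such that for any $\varphi\in C_c^\infty(\Omega)$ and $\eps>0$ there are $\sigma=\sigma(y)$ satisfying {\bf (H$_\sigma$)} and a continuous function $u$ with the following properties.
\begin{enumerate}[\rm(i)]
\item $\|u-\varphi\|_\infty\le\eps$ and $u=0$ outside $\Omega$. On an open subset of $\Omega$ of full measure, $u$ is smooth and $\mathscr A_\sigma u=0$.
\item There are $u_j\in C_c^\infty(\Omega)$ converging uniformly to $u$ such that $\Delta_x^{\alpha/2}u_j$, and $\p_tu_j$ in case {\rm(P)}, converge in $L^q(\mR^n)$. There are smooth $\sigma_j$ satisfying {\bf (H$_\sigma$)}, each equal to $\mI$ outside a compact subset of $\Omega$, such that
$$
\|\mathscr A_\sigma u_j\|_{L^q(\Omega)}+\|\mathscr A_{\sigma_j}u_j\|_{L^q(\Omega)}\to0.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
For a $d\times d$ matrix $T$ and $g\in\cG$, define
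$$
\mu_T(g):=\frac1{4c_\alpha}\int_{S^{d-1}}g(Tz)\,\Sigma(\dif z)+g(*),
$$
where the last term is omitted in case (E). This is a positive linear functional of $g$, and it is jointly continuous in $(T,g)$. By \eqref{REP}, $\mathscr A_\sigma u=\mu_\sigma(\sD u)$.

({\it Step 1}) For $\theta\in\mS_0$ let $T_\theta z:=z_1\theta$. Then
$$
\int g(T_\theta z)\,\Sigma(\dif z)=g(\theta)\int|z_1|^\alpha\,\Sigma(\dif z),
$$
and the last integral is positive by {\bf (H$_\nu$)}. Hence $\mu_{sT_\theta}(g)/\mu_{sT_\theta}(\1)\to g(\theta)$ as $s\to\infty$. In case (P) we also have $\mu_{s\mI}(g)/\mu_{s\mI}(\1)\to g(*)$ as $s\to0$.

Every singular matrix is a limit of matrices of positive determinant, and \eqref{ADM} involves only finitely many $g$. So there are matrices $T^\omega$, $\omega\in\Theta_d$, of positive determinant, for which the means
$$
\pi_\omega:=\mu_{T^\omega}/\mu_{T^\omega}(\1)
$$
form an admissible family. The matrices of positive determinant form a connected open set. Choose a smooth curve $T(s)$, $s\in[0,1]$, in this set, starting at $\mI$ and passing through every $T^\omega$. Let $c_0$ be such that all the $T(s)$ satisfy {\bf (H$_\sigma$)}.

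({\it Step 2}) Take $u_j$, $u$ and $O$ from Proposition \ref{LIM}. For $y\in O$, the continuous function $s\mapsto\mu_{T(s)}(\sD u(y))$ has a zero, by part (c) of that proposition. Let $s(y)$ be its smallest zero, and put $s(y):=0$ outside $O$. This function is Borel, because for $y\in O$ we have $s(y)\le r$ if and only if $\min_{s\le r}|\mu_{T(s)}(\sD u(y))|=0$. With $\sigma(y):=T(s(y))$ we get (i).

({\it Step 3}) The operator $\Delta_x^{\alpha/2}$ is a constant multiple of the average of $D_\theta$ over $S^{d-1}$. So the convergence of $\Delta_x^{\alpha/2}u_j$ and $\p_tu_j$ follows from Proposition \ref{LIM}(b). Parts (a) and (b) of that proposition also give $\sD u_j\to\sD u$ in $L^q(\Omega;\cG)$.

Choose $s_j\in C_c^\infty(\Omega)$ with $0\le s_j\le1$ and $s_j\to s$ almost everywhere, and put $\sigma_j:=T(s_j)$. On $O$,
$$
|\mathscr A_\sigma u_j|+|\mathscr A_{\sigma_j}u_j|\le C\|\sD u_j-\sD u\|+|\mu_{\sigma_j}(\sD u)|.
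$$
The last term is at most $C\|\sD u\|$, and it tends to $|\mu_\sigma(\sD u)|=0$ almost everywhere. Dominated convergence completes the proof.
\end{proof}

The same argument applies to a fixed singular L\'evy measure with a variable intensity. In case (E) the set $\Theta_d$ has $N=d+4\lfloor d/3\rfloor$ elements, so $N=7$ for $d=3$.

\begin{corollary}\label{SEVEN}
There is $c_0=c_0(d,\alpha)$ such that Theorem \ref{MAIN}{\rm(i)} holds, and $\|\sL u_j\|_{L^p(B_1)}\to0$ for $u_j$ as in Theorem \ref{MAIN}{\rm(ii)}, with $\sL_\sigma$ replaced by an operator
$$
\sL=\sum_{\theta\in\Theta_d}a_\theta(x)D_\theta,\qquad a_\theta\text{ measurable},\quad c_0^{-1}\le a_\theta\le c_0.
$$
\end{corollary}

\begin{proof}
For small $r>0$, the means $\pi_\omega(g):=(1-r)g(\omega)+\frac rN\sum_{\theta\in\Theta_d}g(\theta)$ are admissible. Every element of their convex hull has coefficients in $[r/N,1]$. Join them by a polygonal curve in this convex hull, and repeat Steps 2 and 3 above.
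\end{proof}

\subsection{Occupation times}

\begin{proof}[Proof of Theorem \ref{KRYLOV}]
We use case (E) for part (i) and case (P) for part (ii). In case (E) the time variable in the functions below is to be ignored. Let $c_0$ be given by Theorem \ref{BOTH}. Put $\Lambda:=\nu(\{|z|>2c_0\})>0$, and fix $\eps>0$ such that
$$
c:=1-\eps-(1+\eps)\e^{-\Lambda/2}>0.
$$
Fix $\varphi\in C_c^\infty(\Omega)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[0,\frac12]\times B_{1/2}$.

({\it Step 1}) Take $z_0\in{\rm supp}\,\Sigma$ and put $x_l:=3lz_0$ for $l\ge1$. The balls $B_1$ and $B(x_l,1)$ have disjoint closures. Let $\tau$ be the exit time of $Z$ from $B_1$, and define
$$
G_l:=\{\tau\le\tfrac12,\ Z_\tau\in B(x_l,\tfrac12)\},\qquad b_l:=\mP(G_l).
$$
By the compensation formula for the jumps of $Z$,
$$
b_l=\mE\int_0^{\tau\wedge\frac12}\nu\big(B(x_l-Z_t,\tfrac12)\big)\dif t
\ge\nu\big(B(x_l,\tfrac14)\big)\,\mE\int_0^{\tau\wedge\frac12}1_{\{|Z_t|<1/4\}}\dif t>0.
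$$

By Theorem \ref{BOTH}(ii), for each $l$ there are $u^l\in C_c^\infty(\Omega)$ and a smooth $\sigma^l$ satisfying {\bf (H$_\sigma$)}, equal to $\mI$ outside a compact subset of $\Omega$, such that
$$
\|u^l-\varphi\|_\infty\le\eps,\qquad\|f_l\|_{L^q}\le2^{-l}b_l,\qquad\text{where }f_l:=|\mathscr A_{\sigma^l}u^l|1_\Omega.
$$
Define $\sigma(t,x):=\sigma^l(t,x-x_l)$ for $x\in B(x_l,1)$, and $\sigma:=\mI$ elsewhere. Put
$$
f(t,x):=\sum_{l\ge1}b_l^{-1}f_l(t,x-x_l).
$$
Then $f\in L^q$, and $f\in L^1$ by H\"older's inequality on each translate of $\Omega$. The coefficient $\sigma$ is smooth and bounded, so \eqref{SDE} has a unique global strong solution $X$. It agrees with $Z$ on $[0,\tau]$.

({\it Step 2}) On $G_l$, let $\tau_l$ be the first exit time of $X$ from $B(x_l,1)$ after $\tau$, and put $\zeta_l:=\tau_l\wedge(\tau+\frac12)\le1$. A jump of $Z$ of size greater than $2c_0$ produces a jump of $X$ of size greater than $2$, which forces an exit. By the strong Markov property of $Z$,
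$$
\mP\big(G_l\cap\{\tau_l>\tau+\tfrac12\}\big)\le b_l\e^{-\Lambda/2}.
$$
On $G_l$ we have $u^l(\tau,X_\tau-x_l)\ge1-\eps$. The value $u^l(\zeta_l,X_{\zeta_l}-x_l)$ is zero if $\tau_l\le\tau+\frac12$, and is at most $1+\eps$ otherwise. It\^o's formula between $\tau$ and $\zeta_l$ therefore gives
\begin{align*}
\mE\int_0^1f_l(t,X_t-x_l)\dif t
&\ge-\mE\Big[1_{G_l}\int_\tau^{\zeta_l}(\mathscr A_{\sigma^l}u^l)(t,X_t-x_l)\dif t\Big]\\
&=\mE\Big[1_{G_l}\big(u^l(\tau,X_\tau-x_l)-u^l(\zeta_l,X_{\zeta_l}-x_l)\big)\Big]\ge cb_l.
\end{align*}
Dividing by $b_l$ and summing over $l$, we obtain $\mE\int_0^1f(t,X_t)\dif t=\infty$.
\end{proof}

\end{document}
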